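\documentclass[12pt]{amsart}

\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb,enumerate}
\usepackage[colorlinks=true, linkcolor=blue, citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\newtheorem*{cone_theorem}{Positive Cone Theorem~\ref{theorem:cones}}
\newtheorem*{block_theorem}{Block Theorem~\ref{theorem:blocks}}
\newtheorem*{bundle_theorem}{Surface Bundle Theorem~\ref{theorem:bundles}}
\newtheorem*{anosov_theorem}{Anosov Flow Theorem~\ref{theorem:anosov}}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\newcommand\Z{\mathbb Z}
\newcommand\R{\mathbb R}
\newcommand\HH{\mathbb H}
\newcommand\EE{\mathcal E}
\newcommand\TT{\mathcal T}
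\newcommand\Homeo{\textnormal{Homeo}}

\begin{document}

\title{Tiled lines}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The group of a nontrivial fibered knot acts on a circle, and this action lifts to the
line in infinitely many ways. Each lift gives a left order on the group. We show that for
infinitely many lifts the positive cone is finitely generated as a semigroup. In particular,
the group of every hyperbolic fibered knot has isolated left orders. We also show that the
fundamental group of a closed 3-manifold with a co-oriented $\R$-covered Anosov flow has a
left order whose positive cone is given by a regular language. This answers affirmatively the
question of whether a non-elementary hyperbolic group can have such an order. Both results come
from one structure, a {\em tiled line}, which for fibered knots we build by adapting the blocks that Calegari
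and Loukidou use to construct zippers.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

A left order on a group $G$ is determined by its {\em positive cone}, a subsemigroup $P$
with $G=P\sqcup\{1\}\sqcup P^{-1}$. Occasionally the cone has a finite description.
In the best case $P$ is {\em finitely generated} as a semigroup. Then finitely many
inequalities determine the order, which is therefore an isolated point in the space of left
orders of $G$. In the next best case $P$ is {\em regular}: it is the image in $G$ of a regular
language over a finite alphabet of group elements.

Negative curvature seems to be hostile to such descriptions. A finite automaton has no memory
for long words, whereas the sign of a long geodesic word can depend on cancellation between
parts of it that are far apart. This difficulty is real, and it leads to several nonexistence
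theorems, recalled below. It raises two problems.
\begin{enumerate}
\item Can a non-elementary hyperbolic group have a regular positive cone?
\item Can the fundamental group of a finite volume hyperbolic 3-manifold have a finitely
generated positive cone, or any isolated left order?
\end{enumerate}
We show that the answer to both is yes. Integer surgeries on the figure eight knot give
examples for the first problem, and every hyperbolic fibered knot gives examples for the second.

The way around the difficulty is to give up on short words. Let $G$ act on $\R$, and call
$g$ positive if it moves $0$ to the right. Suppose that every interval $[0,g0]$ can be paved
with translates of finitely many model intervals. Walking from tile to tile spells a word for
$g$ in which no letter ever moves us to the left, and the positivity of such a word can be seen
without any memory at all. We call an action with this property a {\em tiled line}.

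\subsection{Blocks and tiles}

Our method for finding tiles for surface bundles draws on the work of Calegari and Loukidou on zippers
\cite{Calegari_Loukidou}. They call a quasimorphism {\em uniform} when its coarse level sets
are coarsely connected. In that case every short edge in a level set is the base of a
{\em block}, whose roof is a path of bounded length in the next level set. Stacking blocks
forever, upwards or downwards, sweeps out paths in the boundary of a hyperbolic group. These
paths make up the two halves of a zipper, and in a hyperbolic 3-manifold a zipper determines a
universal circle.

We start from the circle, and ask for blocks that respect it: the base of a block should be
an arc of the circle, and its roof a subdivision of that arc. The quasimorphism is the
rotation quasimorphism of a lift of the action to $\R$. Instead of stacking blocks in order to
escape to infinity, we stack finitely many of them in order to come back to a fixed level.
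The arcs at that level fall into finitely many orbits, and they are the tiles.

\subsection{Finite descriptions of orders}

Dubrovina and Dubrovin \cite{Dubrovina_Dubrovin} found finitely generated cones in braid
groups, by reversing signs in the Dehornoy order along a chain of convex subgroups. Further
examples, including torus knot groups and certain amalgams of groups with center, are due to
Navas \cite{Navas}, Ito \cite{Ito} and Dehornoy \cite{Dehornoy}. Mann--Rivas \cite{Mann_Rivas}
related isolated orders to rigidity of actions, and Malicet--Mann--Rivas--Triestino \cite{MMRT}
showed that $F_m\times\Z$ has an isolated left order exactly when $m$ is even. Finitely generated
cones in these products were found by Su \cite{Su_products}. The products are the closest
precedent for our work on surface bundles, being the case of trivial monodromy. The use of a
surface with a single puncture, and of a coprimality condition to make the lifts of its cusps
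into a single orbit, goes back to this circle of ideas.

On the negative side, Hermiller--\v{S}uni\'c \cite{Hermiller_Sunic} showed that free products have
no regular cones, and Alonso--Antol\'in--Brum--Rivas \cite{AABR} showed the same for nonabelian
limit groups, including hyperbolic surface groups that are limit groups. Calegari
\cite{Calegari_problems} observed that a cone in a closed hyperbolic 3-manifold group cannot be
given by a regular language of geodesics. Su \cite{Su} proved that a cone in a finitely generated
acylindrically hyperbolic group cannot be given by a regular language of quasigeodesics.
These results leave open whether a non-elementary hyperbolic group can have a regular cone when
no condition is imposed on the words; see \cite{Su,AABR,ARS} for discussion. As far as we know,
no example was known for either of the two problems above.

\subsection{Statement of Results}

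In \S~\ref{section:tiles} we define tiled lines. A tiled line comes with a base point $0$, whose
stabilizer is infinite cyclic, and each generator $b$ of the stabilizer determines a positive
cone $P$. We prove:

\begin{cone_theorem}
The cone $P$ of a tiled line is regular. If there is one orbit of vertices, and $b$ moves to the
left the other endpoint of every tile with an endpoint at $0$, then $P$ is finitely generated.
\end{cone_theorem}

In \S~\ref{section:blocks} we consider an action on a circle with a lift $\rho$ to $\R$, and the
lifts $\rho_n$ obtained by twisting $\rho$ by multiples of a homomorphism $\phi:G\to\Z$.

\begin{block_theorem}
Suppose that frames tile every segment, and that every model segment has an up block and a down
block. Then for all sufficiently large $n$, the $\rho_n(G)$-translates of finitely many segments
tile every segment.
\end{block_theorem}

In \S~\ref{section:bundles} we apply this to the circle at infinity of a fiber.

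\begin{bundle_theorem}
Let $S$ be an oriented surface of finite type with $\chi(S)<0$ and at least one puncture, and let
$G$ be the fundamental group of an orientable $S$-bundle over the circle. Suppose that the action
of $G$ on the circle at infinity of the fiber lifts to $\R$. Then $G$ has a regular positive cone.
If $S$ has exactly one puncture, then $G$ has infinitely many pairwise non-conjugate finitely
generated positive cones.
\end{bundle_theorem}

The lifting hypothesis always holds for fibered knots and links in integral homology spheres,
and for once-punctured torus bundles.

In \S~\ref{section:anosov} we turn to closed manifolds.

\begin{anosov_theorem}
Let $M$ be a closed 3-manifold with an Anosov flow whose weak stable foliation is co-oriented and
$\R$-covered. Then the leaf space is a tiled line for $\pi_1(M)$, and $\pi_1(M)$ has a regular
positive cone.
\end{anosov_theorem}

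Infinitely many closed hyperbolic 3-manifolds satisfy this hypothesis. The cones we obtain for them
are not finitely generated, and we do not decide whether a non-elementary word hyperbolic group can
have a finitely generated cone.

\section{Tiles}\label{section:tiles}

This section defines tiled lines and studies their orders. The result is
Theorem~\ref{theorem:cones}: the positive cone is always regular, and it is finitely generated when
the stabilizer of the base point pushes in the appropriate direction.

\subsection{Definition}

Let $G$ act on $\R$ by orientation-preserving homeomorphisms, not necessarily faithfully. Fix a dense
$G$-invariant subset $V\subset\R$, whose points we call {\em vertices}. A {\em segment} is an
interval $[y,z]$ with $y<z$ and $y,z\in V$. A family of segments {\em tiles} a segment $I$ if $I$ is
the union of finitely many members of the family with disjoint interiors.

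\begin{definition}[Tiled line]\label{definition:tiled}
The action is a {\em tiled line} if
\begin{enumerate}
\item $V$ consists of finitely many $G$-orbits;
\item the stabilizer of each vertex is infinite cyclic; and
\item there is a $G$-invariant family $\EE$ of segments, consisting of finitely many $G$-orbits,
which tiles every segment.
\end{enumerate}
The members of $\EE$ are called {\em tiles}.
\end{definition}

For the rest of the section fix a tiled line. Choose coordinates so that $0$ is a vertex, let $b$ be
either generator of its stabilizer, and define
$$Q:=\{g\in G : g0>0\}, \qquad P:=Q\cup\{b^k : k>0\}.$$

\begin{lemma}[Cone]\label{lemma:cone}
$P$ is the positive cone of a left order whose least positive element is $b$.
\end{lemma}
\begin{proof}
If $g,h\in Q$ then $gh0>g0>0$. Moreover $Q$ is invariant under left and right multiplication by
$\langle b\rangle$, and $G=Q\sqcup\langle b\rangle\sqcup Q^{-1}$. So $P$ is a positive cone. If
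$g\in P$ and $g\ne b$ then $b^{-1}g\in P$, so $b$ is least.
\end{proof}

\subsection{Walking along tiles}

Choose representatives $v_1=0,v_2,\dots,v_k$ for the orbits of vertices, and generators
$b_1=b,b_2,\dots,b_k$ for their stabilizers. From each orbit of tiles choose a representative of
the form $[v_i,av_j]$ with $a\in G$.

Form a finite directed graph $\Gamma$ with nodes $1,\dots,k$. At node $i$ put two {\em short} loops,
labeled $b_i$ and $b_i^{-1}$. For each representative $[v_i,av_j]$ put a {\em long} edge from $i$ to
$j$, labeled $a$. The label of a directed path is the product, in order, of the labels of its edges.

\begin{lemma}[Walks]\label{lemma:walks}
$Q$ is the set of labels of directed paths in $\Gamma$ that begin and end at node $1$ and use at least
one long edge.
\end{lemma}
\begin{proof}
Consider a path that begins at node $1$, ends at node $i$, and has label $x$. Call $xv_i$ its
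{\em position}. Appending a short loop does not change the position. Appending the long edge associated
to $[v_i,av_j]$ changes the position from $xv_i$ to $xav_j$, which lies strictly to its right. Hence the
label of any path as in the statement is in $Q$.

Conversely let $g\in Q$, and tile $[0,g0]$. We construct a path whose position crosses these tiles in
order. Suppose that the path constructed so far has label $x$ and position $xv_i$, and that this is the
left endpoint of the next tile. That tile has the form $x'[v_i,av_j]$, where $[v_i,av_j]$ is one of the
representatives. Since $x'v_i=xv_i$ we have $x'\in x\langle b_i\rangle$. So we may append short loops to
change the label to $x'$, and then append the long edge labeled $a$.

After the last tile the position is $g0$. Thus the path ends at node $1$ and its label lies in
$g\langle b\rangle$. Appending short loops makes the label equal to $g$.
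\end{proof}

When $V=G0$ the graph has a single node. In this case let $A$ denote the finite set of labels of long
edges. The tiles are the translates of the segments $[0,a0]$ with $a\in A$, and Lemma~\ref{lemma:walks}
says that $Q$ is the semigroup generated by $\langle b\rangle A\langle b\rangle$.

\subsection{Absorbing the stabilizer}

Negative powers of $b$ occur in the words of Lemma~\ref{lemma:walks}, but they do not belong to $P$. To
obtain finite generation we must get rid of them.

\begin{lemma}[Absorption]\label{lemma:absorption}
Suppose that $V=G0$, and that for every $a\in A$ we have
$$b(a0)<a0 \quad\text{and}\quad b(a^{-1}0)<a^{-1}0.$$
Then $P$ is a finitely generated semigroup.
\end{lemma}
\begin{proof}
For $a\in A$ define $w_a:=a^{-1}b^{-1}a$ and $u_a:=ab^{-1}a^{-1}$. The two inequalities say that
$w_a$ and $u_a$ belong to $Q$. For every $i\ge0$ we have
\begin{equation}\label{equation:absorb}
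b^{-i}a=aw_a^i \qquad\text{and}\qquad ab^{-i}=u_a^ia.
\end{equation}

Since $G0$ is dense, there is $g$ with $0<g0<w_a0$. Both $g$ and $g^{-1}w_a$ are in $Q$. Writing
$g^{-1}w_a$ as a product of elements of $\langle b\rangle A\langle b\rangle$ and separating off the end
of the product, we obtain an expression
$$w_a=y_a\,a'\,b^{\ell} \qquad\text{with } y_a\in Q,\quad a'\in A,\quad \ell\in\Z.$$
Let $N\subset P$ be the semigroup generated by $b$ together with the elements $a,u_a,w_a,y_a$ for
$a\in A$.

By the second identity in \eqref{equation:absorb}, $ab^j\in N$ for all $a\in A$ and all $j\in\Z$.
It follows that $b^iab^j\in N$ whenever $i\ge0$. For $i\ge1$ the first identity gives
$$b^{-i}ab^j=a\,w_a^{i-1}\,y_a\,(a'b^{\ell+j})\in N.$$
Thus $N$ contains $\langle b\rangle A\langle b\rangle$, and therefore contains $Q$. It also contains the
positive powers of $b$, so $N=P$.
\end{proof}

The hypothesis asks $b$ to push to the left on {\em both} sides of $0$, as a parabolic element does,
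although $b$ has been declared positive. This is the same reversal of sign that appears in
\cite{Dubrovina_Dubrovin}. Something of the kind is necessary:

\begin{lemma}[Pushing right]\label{lemma:pushing_right}
If there are points $s$ arbitrarily close to $0$ with $bs>s$, then $P$ is not finitely generated.
\end{lemma}
\begin{proof}
The condition $bs>s$ is open, so we may take $s\in V$. Let $\Sigma\subset P$ be finite. If $s$ is close
enough to $0$, then every element of $\Sigma$ moves $s$ to the right, and hence so does every product of
such elements. If $\Sigma$ generated $P$, no nontrivial element of $G$ would fix $s$. But the stabilizer
of a vertex is nontrivial.
\end{proof}

\subsection{Main Theorem}

\begin{theorem}[Cones from tiles]\label{theorem:cones}
The cone $P$ of a tiled line is regular. If there is one orbit of vertices, and $b$ moves to the
left the other endpoint of every tile with an endpoint at $0$, then $P$ is finitely generated.
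\end{theorem}
\begin{proof}
The words read along the paths of Lemma~\ref{lemma:walks} form a regular language, since an automaton
needs only to remember the current node and whether a long edge has been used. The union of this language
with $\{b^k:k>0\}$ is regular and has image $P$.

For the second assertion, note that $[0,a0]$ and $[a^{-1}0,0]$ are tiles for every $a\in A$, and apply
Lemma~\ref{lemma:absorption}.
\end{proof}

\section{Blocks}\label{section:blocks}

In the examples it is easy to tile the line using the action of $G$ together with an extra, central,
translation. This section explains how blocks allow one to dispense with the translation
(Theorem~\ref{theorem:blocks}).

\subsection{Lifts}

Let $G$ act on the circle $\R/\Z$ by orientation-preserving homeomorphisms, preserving a dense subset
$C$. Let $V\subset\R$ be the preimage of $C$, and let $\tau$ be the translation $y\mapsto y+1$. A {\em lift}
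is a homomorphism $\rho:G\to\Homeo^+(\R)$ covering the action on the circle. Its image commutes with
$\tau$ and preserves $V$. A lift exists if and only if the Euler class of the action vanishes in
$H^2(G;\Z)$.

Fix a lift $\rho$ and a homomorphism $\phi:G\to\Z$. For each integer $n$ we get another lift
$$\rho_n(x):=\rho(x)\,\tau^{n\phi(x)}.$$

\subsection{Frames and heights}

Fix finitely many segments $I_1,\dots,I_m$, which we call the {\em model segments}.

\begin{definition}[Frame; Height]
A {\em frame} is a triple $(x,k,i)$ with $x\in G$, $k\in\Z$ and $1\le i\le m$. It {\em carries} the
segment $\rho(x)\tau^kI_i$. A set of frames tiles a segment if the segments that they carry do so.
The {\em $n$-height} of the frame $(x,k,i)$ is the integer $k-n\phi(x)$.
\end{definition}

A frame $(x,k,i)$ of $n$-height $h$ carries the segment $\rho_n(x)\tau^hI_i$. So the segments carried by
frames of bounded $n$-height fall into finitely many $\rho_n(G)$-orbits.

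\begin{definition}[Block]
An {\em up block} on $I_i$ is a finite set of frames $(x,k,j)$ with $\phi(x)=1$ that tiles $I_i$.
A {\em down block} is defined in the same way, with $\phi(x)=-1$.
\end{definition}

Suppose that an up block and a down block have been chosen on each model segment. Let $D$ be the largest
value of $|k|$ among the frames in these blocks. The important point is that $D$ does not depend on $n$.

\begin{lemma}[Stacking a block]\label{lemma:stacking}
Let $\epsilon=\pm1$. A segment carried by a frame of $n$-height $h$ is tiled by frames whose $n$-heights
lie in $[h-\epsilon n-D,\;h-\epsilon n+D]$.
\end{lemma}
\begin{proof}
Let the frame be $(x,k,i)$, and let $(x',k',j)$ range over the block on $I_i$ with $\phi(x')=\epsilon$.
Since $\tau$ commutes with $\rho(G)$, the frames $(xx',k+k',j)$ tile $\rho(x)\tau^kI_i$. The $n$-height of
such a frame is $h+k'-\epsilon n$.
\end{proof}

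\begin{theorem}[Tiles from blocks]\label{theorem:blocks}
Suppose that frames tile every segment, and that every model segment has an up block and a down
block. Then for all sufficiently large $n$, the $\rho_n(G)$-translates of finitely many segments
tile every segment.
\end{theorem}
\begin{proof}
Let $n>D$. We claim that every segment is tiled by frames whose $n$-height has absolute value at most $n$.
Since frames tile every segment, it is enough to check this for the segment carried by a single frame,
say of $n$-height $h$. We use induction on $|h|$.

If $|h|\le n$ there is nothing to do. If $h>n$, apply Lemma~\ref{lemma:stacking} with $\epsilon=1$. Each
of the new heights $h'$ satisfies
$$-h<-D<h-n-D\le h'\le h-n+D<h,$$
so $|h'|<|h|$ and the inductive hypothesis applies to each of the finitely many new frames. If $h<-n$, use
$\epsilon=-1$ in the same way. This proves the claim.

Thus the $\rho_n(G)$-translates of the segments $\tau^hI_i$, for $|h|\le n$ and $1\le i\le m$, tile every
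segment.
\end{proof}

\begin{remark}
Here is the dictionary with \cite[\S~4]{Calegari_Loukidou}. The function $\psi_n(x):=\rho_n(x)(0)$ is aquasimorphism. If the segment carried by $(x,k,i)$ meets $[0,1]$, then the $n$-height of the frame is
$-\psi_n(x)$ up to a bounded error. The proof above therefore stacks blocks on a path until it lies in a
coarse level set of $\psi_n$. The additional feature of our blocks is that the path remains monotone in
the circle throughout. Quasimorphisms of this kind, coming from actions that commute with a translation,
were studied by Thurston in his theory of slitherings \cite{Thurston_circles}.
\end{remark}

\section{Surface bundles}\label{section:bundles}

We now construct blocks for bundles with punctured fiber, and deduce Theorem~\ref{theorem:bundles}.
The monodromy is arbitrary; the case of most interest is the pseudo-Anosov one, in which the bundle
is hyperbolic.

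\subsection{The universal circle}

Let $S$ be a connected oriented surface of finite type with $\chi(S)<0$ and at least one puncture. Give it a
complete hyperbolic metric of finite area. Let $M$ be the mapping torus of an orientation-preserving
diffeomorphism $f$ of $S$, which we may take to be an isometry near the cusps. Write $G=\pi_1(M)$ and
$F=\pi_1(S)$, and let $\phi:G\to\Z$ be the surjection with kernel $F$.

The group $G$ acts on $\tilde S=\HH^2$, with $x$ acting as a lift of $f^{\phi(x)}$. These lifts are
bilipschitz, so we obtain an orientation-preserving action of $G$ on the circle at infinity which extends
the Fuchsian action of $F$. We identify this circle with $\R/\Z$. The set $C$ of parabolic fixed points of
$F$ is dense and $G$-invariant, and consists of finitely many $F$-orbits.

For $p\in C$ let $H_p$ be the stabilizer of $p$ in $G$. The intersection $H_p\cap F$ is generated by a
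parabolic element $c$, and $\phi(H_p)\ne0$ because $C$ has finitely many $F$-orbits. Conjugation by an
element of $H_p$ preserves the direction in which $c$ moves points, so $c$ is central in $H_p$. Hence
$H_p\cong\Z^2$.

From now on we assume that the action has a lift $\rho$, and use the notation of \S~\ref{section:blocks}.

\subsection{Fans}

Fix an ideal geodesic triangulation of $S$, and let $\TT$ be its lift to $\HH^2$. The set of ideal vertices
of $\TT$ is $C$. Call a segment {\em basic} if it has length less than $1$ and its endpoints project to the
endpoints of an edge of $\TT$.

A homeomorphism commuting with $\tau$ preserves the property of having length less than $1$. Thus the set of
basic segments is invariant under $\rho(F)$ and $\tau$, and it consists of finitely many orbits of the group
that they generate. Take the model segments $I_1,\dots,I_m$ to be representatives of these orbits. Then every
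basic segment is carried by a frame $(x,k,i)$ with $x\in F$.

\begin{lemma}[Fan]\label{lemma:fan}
Basic segments tile every segment.
\end{lemma}
\begin{proof}
Since $V$ is dense, it is enough to consider a segment of length less than $1$. It projects homeomorphically
to an arc $J$ of the circle with distinct endpoints $p,q\in C$. Let $\gamma$ be the geodesic from $p$ to $q$.
If $\gamma$ is an edge of $\TT$, the segment is basic.

Otherwise each end of $\gamma$ eventually stays in a single triangle, so $\gamma$ crosses only finitely many
triangles. Their union is an ideal polygon having $p$ and $q$ among its vertices. The vertices of this polygon
that lie in $J$ cut $J$ into finitely many arcs. The endpoints of each of these arcs are consecutive vertices of
the polygon, and so are joined by an edge of $\TT$. Lifting these arcs gives the required tiling.
\end{proof}

Ideal triangulations were used in a related way by Rourke--Wiest \cite{Rourke_Wiest} to study orders on mapping
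class groups.

\begin{lemma}[Blocks exist]\label{lemma:blocks_exist}
Every model segment has an up block and a down block.
\end{lemma}
\begin{proof}
Choose $t\in G$ with $\phi(t)=1$, and let $\epsilon=\pm1$. By Lemma~\ref{lemma:fan}, the segment
$\rho(t^{-\epsilon})I_i$ is tiled by finitely many frames $(x,k,j)$ with $x\in F$. The frames
$(t^\epsilon x,k,j)$ then tile $I_i$, and $\phi(t^\epsilon x)=\epsilon$.
\end{proof}

\subsection{Cusps}

For $p\in C$ define a homomorphism $r:H_p\to\Z$ by
$$\rho(x)(\tilde p)=\tilde p+r(x),$$
where $\tilde p\in V$ is any lift of $p$. The corresponding homomorphism for $\rho_n$ is $r_n:=r+n\phi$. The
stabilizer of $\tilde p$ under $\rho_n$ is the kernel of $r_n$. The $\rho_n(G)$-orbits of vertices lying over
the orbit $Gp$ are in bijection with $\Z/r_n(H_p)$.

\begin{lemma}[Twisted lifts are tiled]\label{lemma:twisted_tiled}
For all sufficiently large $n$ the action $\rho_n$ is a tiled line with vertex set $V$, and all its tiles may be
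taken to have length less than $1$.
\end{lemma}
\begin{proof}
Since $\phi(H_p)\ne0$, the homomorphism $r_n$ is nonzero when $n$ is large. Its kernel is then infinite cyclic
and its image has finite index. Applying this to one point from each of the finitely many $G$-orbits in $C$ gives
properties (1) and (2) of Definition~\ref{definition:tiled}.

Lemmas~\ref{lemma:fan} and~\ref{lemma:blocks_exist} verify the hypotheses of Theorem~\ref{theorem:blocks}, which
gives property (3). The tiles produced in its proof are translates of the $\tau^hI_i$, so they have length less
than $1$.
\end{proof}

Now suppose that $S$ has exactly one puncture, and genus $g\ge1$. Fix $p\in C$ and choose coordinates so that
$0\in\R$ is a lift of $p$. Since $F$ is transitive on $C$, we have $H_p=\langle c,t\rangle$ for some $t$ with
$\phi(t)=1$.

The element $c$ is a product of $g$ commutators of standard generators of $F$. We use the classical fact that
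the corresponding product of commutators of lifts has translation number $\pm\chi(S)$. This is the Gauss--Bonnet
theorem, or the case of equality in the Milnor--Wood inequality; see \cite{Goldman} or \cite{Calegari_scl}. Thus
$$r(c)=\pm(2g-1)\ne0.$$
In particular there are infinitely many positive integers $n$ for which $r(t)+n$ is coprime to $r(c)$. Call these
integers {\em good}.

\begin{lemma}[Parabolic stabilizer]\label{lemma:parabolic}
Let $n$ be good and sufficiently large. Then $\rho_n(G)$ is transitive on $V$, and the stabilizer of $0$ is
generated by
$$\beta_n:=c^{\,r(t)+n}\,t^{-r(c)}.$$
The only fixed point of $\beta_n$ in the circle is $p$. One of $\rho_n(\beta_n^{\pm1})$ moves every point of
$\R-\Z$ to the left.
\end{lemma}
\begin{proof}
The values $r_n(c)=r(c)$ and $r_n(t)=r(t)+n$ are coprime. So $r_n$ is surjective, which gives transitivity, and
its kernel is generated by $\beta_n$.

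Use the upper half-plane to identify the complement of $p$ in the circle with a line on which $c$ acts as a unit
translation. The element $t^{-r(c)}$ commutes with $c$, so it moves points of this line by at most some constant
$E$, which does not depend on $n$. If $r(t)+n>E$, then $\beta_n$ has no fixed point on this line.

It follows that $\rho_n(\beta_n)$ fixes $0$ and $1$ and no point between them. It commutes with $\tau$, so it moves
all points of $\R-\Z$ in the same direction.
\end{proof}

\subsection{Main Theorem}

\begin{theorem}[Cones from bundles]\label{theorem:bundles}
Let $S$ be an oriented surface of finite type with $\chi(S)<0$ and at least one puncture, and let
$G$ be the fundamental group of an orientable $S$-bundle over the circle. Suppose that the action
of $G$ on the circle at infinity of the fiber lifts to $\R$. Then $G$ has a regular positive cone.
If $S$ has exactly one puncture, then $G$ has infinitely many pairwise non-conjugate finitely
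generated positive cones.
\end{theorem}
\begin{proof}
The first assertion follows from Lemma~\ref{lemma:twisted_tiled} and Theorem~\ref{theorem:cones}.

Suppose $S$ has one puncture, and let $n$ be good and large. Let $b_n$ be whichever of $\beta_n^{\pm1}$ moves
$\R-\Z$ to the left under $\rho_n$, and let $P_n$ be the cone determined by $\rho_n$ and $b_n$. There is one orbit
of vertices, by Lemma~\ref{lemma:parabolic}. Tiles have length less than $1$, so if a tile has an endpoint at $0$,
then its other endpoint is not an integer and is moved to the left by $b_n$. By Theorem~\ref{theorem:cones} the
cone $P_n$ is finitely generated.

Suppose $xP_nx^{-1}=P_{n'}$. Conjugation by $x$ takes the least positive element of one order to that of the other,
so $xb_nx^{-1}=b_{n'}$ by Lemma~\ref{lemma:cone}. Each of $b_n$ and $b_{n'}$ has $p$ as its only fixed point in the
circle, so $x\in H_p$. This group is abelian, so $b_n=b_{n'}$. Comparing exponents of $t$ and then of $c$ gives
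$n=n'$.
\end{proof}

\begin{corollary}[Knots and links]\label{corollary:knots}
The group of every nontrivial fibered knot in an integral homology sphere has infinitely many pairwise
non-conjugate finitely generated positive cones, and hence infinitely many isolated left orders. The group of every
fibered link in an integral homology sphere whose fiber has negative Euler characteristic has a regular positive
cone.
\end{corollary}
\begin{proof}
We must check that the Euler class vanishes. The complement $M$ is aspherical and $H_1(M;\Z)$ is torsion-free, so
$H^2(G;\Z)=\textnormal{Hom}(H_2(M;\Z),\Z)$. The group $H_2(M;\Z)$ is generated by peripheral tori. Each peripheral
subgroup fixes a point in the circle, so the Euler class is zero on each of these tori.

Finally, a cone that contains a generating set of $P$ contains $P$, and is therefore equal to $P$. So a finitely
generated cone is isolated.
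\end{proof}

\begin{example}[Figure eight knot]
Here $g=1$, so $r(c)=\pm1$ and every $n$ is good. We may take $t$ to be a meridian and $c$ a longitude. For every
sufficiently large $n$ we get a finitely generated cone in the figure eight knot group, whose least element is a
peripheral element of slope $\pm1/(r(t)+n)$.
\end{example}

\begin{example}[Punctured torus bundles]
Choose hyperbolic metrics on the fibers, varying continuously. Sending a unit vector to the endpoint of its geodesic
ray identifies the unit tangent bundle along the fibers with the circle bundle defined by the action of $G$. For a
once-punctured torus the monodromy may be taken to be linear. The tangent bundle along the fibers is then pulled back
from an oriented plane bundle over the base circle, and so it is trivial. Thus Theorem~\ref{theorem:bundles} gives
finitely generated cones for every orientable once-punctured torus bundle.
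\end{example}

\begin{remark}
The restriction to one puncture in the second assertion cannot be dropped. For the product of a twice-punctured torus
with a circle we have $G=F_3\times\Z$, which has no isolated left orders by \cite{MMRT}.
\end{remark}

\section{Anosov flows}\label{section:anosov}

The argument of \S~\ref{section:bundles} does not apply to a closed fiber, because the Euler class of the circle action
is then nonzero on the fiber. In this section we obtain tiled lines for closed manifolds from Anosov flows
(Theorem~\ref{theorem:anosov}). The flow itself does the work of subdividing segments.

\subsection{\texorpdfstring{$\R$}{R}-covered flows}

Let $\Phi$ be a smooth Anosov flow on a closed Riemannian 3-manifold $M$, and let $G=\pi_1(M)$. The flow is
{\em $\R$-covered} if the leaf space of the weak stable foliation in $\tilde M$ is homeomorphic to $\R$. We assume
this, and we assume that the foliation is co-oriented, so that $G$ acts on $\R$ preserving orientation. Let
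$\pi:\tilde M\to\R$ be the projection to the leaf space.

We use the following standard facts; see \cite{Barbot,Fenley,Plante}.
\begin{enumerate}
\item An $\R$-covered Anosov flow is transitive. A transitive Anosov flow has closed orbits, and each of its weak stable
leaves is dense.
\item Let $L$ be the weak stable leaf of a closed orbit $\gamma$. Then $L$ is $\pi_1$-injective with infinite cyclic
fundamental group, and every orbit in $L$ converges to $\gamma$ in forward time. The holonomy around $\gamma$ has an
attracting or repelling fixed point at $L$.
\item The strong unstable foliation is invariant under the flow and transverse to the weak stable foliation.
\end{enumerate}

An {\em unstable arc} is a compact arc in a strong unstable leaf. The restriction of $\pi$ to an unstable arc in
$\tilde M$ is locally injective, and hence strictly monotone.

Fix $\gamma$ and $L$ as in (2). Choose coordinates so that $0\in\R$ is a lift of $L$, and let $V:=G0$. By (1) the set
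$V$ is dense, and by (2) the stabilizer $\langle b\rangle$ of $0$ is infinite cyclic. It remains to find tiles.

\subsection{Cutting unstable arcs}

We cut unstable arcs along a compact piece of $L$, as in the construction of Markov partitions \cite{Ratner}.

\begin{lemma}[Cutting surface]\label{lemma:cutting}
There is a compact set $K\subset L$ such that
\begin{enumerate}
\item every orbit in $L$ eventually enters $K$ and stays there; and
\item every unstable arc of length $1$ in $M$ meets $K$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $K_0$ be a compact neighborhood of $\gamma$ in $L$ which the forward flow maps into itself, and let
$K_T:=\Phi_{-T}(K_0)$. These sets increase with $T$, their interiors in $L$ exhaust $L$, and each satisfies (1).

Let $\sigma$ be an unstable arc of length $1$. Since $L$ is dense and $\sigma$ is transverse to the weak stable
foliation, the interior of $\sigma$ meets the interior of some $K_T$. By transversality, all nearby unstable arcs of
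length $1$ meet the same $K_T$. The space of unstable arcs of length $1$ is compact, so a single $K_T$ meets all of them.
\end{proof}

Choose a compact subset $Y$ of the leaf $\pi^{-1}(0)$ that projects onto $K$. The preimage of $K$ in $\tilde M$ is then
$GY$, and $\pi(xY)=x0$ for every $x\in G$. Define
$$A:=\{a\in G : a0>0 \text{ and } d(Y,aY)\le1\}.$$
This set is finite, because $G$ acts properly discontinuously on $\tilde M$. Let $\EE$ be the family of all segments
$x[0,a0]$ with $x\in G$ and $a\in A$.

\begin{lemma}[Shadows are tiled]\label{lemma:shadows}
If $\sigma$ is an unstable arc in $\tilde M$ and $\pi(\sigma)$ is a segment, then $\EE$ tiles $\pi(\sigma)$.
\end{lemma}
\begin{proof}
Flowing $\sigma$ forward gives another unstable arc with the same image under $\pi$. The endpoints of $\sigma$ lie on
lifts of $L$. So by Lemma~\ref{lemma:cutting}(1), after flowing forward for long enough we may assume that both
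endpoints lie in $GY$.

The compact arc $\sigma$ meets finitely many translates of $Y$. It meets each of them in at most one point, because
$\pi$ is injective on $\sigma$. Thus $\sigma\cap GY$ is a finite set $z_0,z_1,\dots,z_k$, which we list in increasing
order of $\pi$. The points $z_0$ and $z_k$ are the endpoints of $\sigma$. By Lemma~\ref{lemma:cutting}(2), consecutive
points are at distance at most $1$.

Choose $x_i\in G$ with $z_i\in x_iY$. Then $a_i:=x_{i-1}^{-1}x_i$ belongs to $A$, and $\pi(\sigma)$ is tiled by the
segments $[x_{i-1}0,x_i0]=x_{i-1}[0,a_i0]$ for $1\le i\le k$.
\end{proof}

\subsection{Main Theorem}

\begin{theorem}[Cones from flows]\label{theorem:anosov}
Let $M$ be a closed 3-manifold with an Anosov flow whose weak stable foliation is co-oriented and
$\R$-covered. Then the leaf space is a tiled line for $\pi_1(M)$, and $\pi_1(M)$ has a regular
positive cone.
\end{theorem}
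\begin{proof}
Every point of $\R$ lies in the interior of the image of some unstable arc. Since $V$ is dense and segments are compact,
any segment can be cut at finitely many vertices into smaller segments, each contained in the image of a single unstable
arc. Each of these smaller segments is the image of a subarc, and so is tiled by $\EE$ according to
Lemma~\ref{lemma:shadows}.

Thus $\EE$ tiles every segment, and the action is a tiled line. Now apply Theorem~\ref{theorem:cones}.
\end{proof}

\begin{corollary}[Hyperbolic groups]\label{corollary:hyperbolic}
There are infinitely many closed hyperbolic 3-manifolds whose fundamental groups have regular positive cones. In
particular, a non-elementary hyperbolic group can have a regular left order.
\end{corollary}
\begin{proof}
Let $M_n$ be the result of $n$-surgery on the figure eight knot, for an integer $n\ne0$. It is obtained by Goodman
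surgery \cite{Goodman} on the orbit of the origin in the suspension flow of
$\left(\begin{smallmatrix}2&1\\1&1\end{smallmatrix}\right)$, and so it carries an Anosov flow with co-oriented
foliations. Fenley \cite{Fenley} proved that this flow is $\R$-covered. The manifold $M_n$ is hyperbolic for $|n|\ge5$
by Thurston \cite{Thurston_notes}, and $H_1(M_n;\Z)=\Z/n\Z$. Apply Theorem~\ref{theorem:anosov}.
\end{proof}

\begin{remark}
The language in Corollary~\ref{corollary:hyperbolic} is as simple as one could hope for. It consists of the positive
powers of $b$, together with all words in the alphabet $A\cup\{b,b^{-1}\}$ that contain a letter of $A$. There is no
conflict with the theorem of Su \cite{Su}, which shows that these words cannot be uniformly quasigeodesic.
\end{remark}

\subsection{Finite generation}

In Theorem~\ref{theorem:anosov} the point $0$ is an attracting or repelling fixed point of $b$. Thus $b$ pushes to the
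right on one side of $0$, whichever generator of the stabilizer we choose, and Lemma~\ref{lemma:pushing_right} shows
that the cone is not finitely generated. In Theorem~\ref{theorem:bundles} the parabolic behavior needed for finite
generation was supplied by a cusp, that is, by a subgroup $\Z^2$. We do not know whether this is unavoidable.

\begin{question}
Does some non-elementary word hyperbolic group have a finitely generated positive cone, or an isolated left order?
\end{question}

\begin{question}
Which closed hyperbolic 3-manifold groups have regular positive cones? Does every such group have a finite index subgroup
with a regular positive cone?
\end{question}

\end{document}
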